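\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title[Semilinear equations with Lipschitz metrics]{The anisotropic Calder\'on problem for semilinear equations with Lipschitz metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $-\Delta_gu+qu^m=0$ on a compact manifold of dimension at least three, where the metric $g$ is only Lipschitz and $q$ is continuous and positive. For every integer $m\ge 9$ we prove that the Dirichlet-to-Neumann map on an arbitrary open piece of the boundary determines the manifold, the metric and $q$ up to isometry. For $m\ge10$ it is enough to measure the flux through one fixed electrode. No geometric assumption is made, and Lipschitz continuity cannot be replaced by H\"older continuity.
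\end{abstract}

\maketitle

\section{Introduction}

Steady diffusion with absorption is described by a semilinear elliptic equation. In an anisotropic body the diffusivity is a tensor, and in dimensions three and higher it can be encoded in a Riemannian metric. Since materials need not be smooth, one would like to know how much regularity is needed for boundary measurements to determine this metric. When only part of the boundary is accessible, the natural candidate is Lipschitz continuity: unique continuation holds for Lipschitz metrics \cite{AKS} and fails for H\"older ones \cite{Mi}.

We reach this threshold for nonlinearities of sufficiently high degree. Let $M$ be a compact connected smooth manifold of dimension $n\ge3$, with smooth nonempty boundary and interior $M^\circ$. Let $g$ be a Riemannian metric on $M$ whose coefficients are Lipschitz in smooth charts. For an integer $m\ge2$ we consider
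\begin{equation}\label{eq:main}
-\Delta_gu+qu^m=0\quad\text{in }M^\circ,\qquad u=f\quad\text{on }\p M.
\end{equation}
The task is to recover $M$, $g$ and $q$ from measurements on an open set $\Gamma\subset\p M$.

The linear problem goes back to Calder\'on \cite{Ca}. With full data, scalar conductivities were recovered in \cite{SU} in the smooth case and in \cite{CR} in the Lipschitz case. A counterexample with bounded measurable conductivities is given in \cite{OAI2}. For anisotropic media, uniqueness was proved for real-analytic metrics \cite{LeU,LaU} and within certain conformal classes \cite{DKSaU}. General smooth metrics were treated only recently, in \cite{OAI1}. The paper \cite{CFKU} extends that result to unknown manifolds and lower order terms, and proves the density of products of two solutions. These arguments use geodesic spheres, curvature and the second variation of the distance, which are not available for Lipschitz metrics. For H\"older metrics, uniqueness from local data is false \cite{DKN}.

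Inverse problems for semilinear elliptic equations were first approached by linearizing once, see \cite{IS}. Higher order linearization was introduced for wave equations in \cite{KLU}. It was applied to \eqref{eq:main} in \cite{FO,LLLS}, where $q$ is recovered on known transversally anisotropic manifolds. In \cite{ST} it is shown that, on a known background, a measurement at one boundary point can determine the nonlinearity. An unknown smooth metric and a quasilinear term are recovered in \cite{Lin}, with the metric obtained from the linear theorem of \cite{CFKU}. We know of no uniqueness theorem for the linear problem with general Lipschitz metrics. Here the metric is recovered from the nonlinear term, and none of these uniqueness results is used.

\subsection{Direct problem}
Boundary values are real unless stated otherwise. We denote by $v_f$ the $g$-harmonic function with boundary value $f$. The following standard result makes the measurements meaningful.

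\begin{theorem}\label{thm:direct}
Let $g$ be Lipschitz, $q\in C(M;\R)$ and $m\ge2$. There are $\epsilon_0,C>0$ such that, for $f\in C^\infty(\p M)$ with $\|f\|_{L^\infty}<\epsilon_0$, problem \eqref{eq:main} has a unique real solution $u\in H^1(M)$ with $\|u\|_{L^\infty}\le2\epsilon_0$. It lies in $W^{2,p}(M)$ for all $p<\infty$, and
\[
\|u\|_{L^\infty}\le2\|f\|_{L^\infty},\qquad \|u-v_f\|_{L^\infty}\le C\|f\|_{L^\infty}^m .
\]
\end{theorem}

\subsection{Inverse problem}
Let $\Gamma\subset\p M$ be open and nonempty. The \emph{local Dirichlet-to-Neumann map} is given by
\[
\langle\Lambda_{g,q}(f),f'\rangle=\int_\Gamma f'\,\p_\nu u\,dS_g,\qquad f,f'\in C_c^\infty(\Gamma),\quad \|f\|_{L^\infty}<\epsilon_0,
\]
where $u$ is the solution in Theorem~\ref{thm:direct} and $\nu$ is the outer unit normal. An \emph{electrode} is a function $f_0\in C_c^\infty(\Gamma)$ with $f_0\ge0$, $f_0\not\equiv0$ and $\supp f_0\ne\Gamma$. When two manifolds are compared, $\Gamma$ is an open subset of both boundaries, the two copies being identified by a given diffeomorphism.

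\begin{theorem}\label{thm:inverse}
For $j=1,2$, let $M_j$ be a compact connected smooth manifold with boundary, of dimension $n\ge3$. Let $g_j$ be a Lipschitz metric on $M_j$, and let $q_j\in C(M_j)$ be positive. Suppose that one of the following holds for all $f\in C_c^\infty(\Gamma)$ with $\|f\|_{L^\infty}$ sufficiently small:
\begin{itemize}
\item[(a)] $m\ge9$ and $\Lambda_{g_1,q_1}(f)=\Lambda_{g_2,q_2}(f)$;
\item[(b)] $m\ge10$ and $\langle\Lambda_{g_1,q_1}(f),f_0\rangle=\langle\Lambda_{g_2,q_2}(f),f_0\rangle$ for one fixed electrode $f_0$.
\end{itemize}
Then there is a homeomorphism $\Phi:M_1\to M_2$, which is a $C^1$ diffeomorphism between the interiors, such that
\[
\Phi|_\Gamma=\mathrm{Id},\qquad \Phi^*g_2=g_1\ \text{ in }M_1^\circ,\qquad q_2\circ\Phi=q_1 .
\]
\end{theorem}

For smooth metrics, case (a) follows from \cite{CFKU}. In case (b) the data do not contain the linear Dirichlet-to-Neumann map, so that reduction is unavailable even for smooth metrics.

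\begin{remark}
The theorem is false for H\"older metrics, for which the fluxes are understood weakly. In \cite{DKN} one finds a H\"older metric $g$ and positive $g$-harmonic functions $c$, with $c=1$ and $\p_\nu c=0$ on $\Gamma$, such that $\tilde g=c^{4/(n-2)}g$ is not isometric to $g$. We have $\Delta_{\tilde g}u=c^{-\frac{n+2}{n-2}}\Delta_g(cu)$. The substitution $u\mapsto cu$ therefore shows that $(g,q)$ and $(\tilde g,c^{\,m-\frac{n+2}{n-2}}q)$ have the same local Dirichlet-to-Neumann map, for every $m$.
\end{remark}

\begin{remark}
We do not settle the exponents $2\le m\le8$, nor the linear problem, for Lipschitz metrics.
\end{remark}

The term of order $m$ in the data gives the integrals of products of ten harmonic functions against a positive measure. We construct four complex geometrical optics solutions whose directions of growth are the vertices of a regular tetrahedron. Their product $F$ has a Gaussian peak at a chosen point $x\in M_1$. The solutions on $M_2$ with the same boundary values are unknown. However, the integral of $|F|^2v^2$ has ten factors and a nonnegative integrand on both manifolds, and it is relatively small whenever the harmonic function $v$ vanishes at $x$. This forces the corresponding product on $M_2$ to concentrate at a single point, which will be $\Phi(x)$. The construction works near a region where the manifolds have already been identified, and we enlarge that region until it fills $M_1$.

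Several ingredients are borrowed. Identifying points through the values of harmonic functions is the Poisson embedding method of \cite{LLS}. Our solutions are obtained from a Carleman estimate of H\"ormander \cite{Ho}, in the way that peak sections are obtained in complex geometry \cite{Ti}. An inversion was used for local data in \cite{DKSjU}, and two weights were used to get past critical points in \cite{Bu}. There is also an analogy with Plotkin's theorem on $L^p$ isometries between spaces of harmonic functions, see \cite{Ko}. That theorem excludes even $p$, where the norm carries only finitely many moments, as our identity does.

Section~\ref{sec:direct} contains the proof of Theorem~\ref{thm:direct}, and Section~\ref{sec:asymp} the expansion of the Dirichlet-to-Neumann map. Theorem~\ref{thm:inverse} is proved in Section~\ref{sec:proof}.

\section{Well-posedness of the direct problem}\label{sec:direct}

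In coordinates, $\Delta_g$ has Lipschitz leading coefficients and bounded first order coefficients. We use the following classical facts on compact connected manifolds with smooth nonempty boundary. See \cite[Chapters 3, 8, 9]{GT} for the first two and \cite{AKS} for the third.
\begin{itemize}
\item For $1<p<\infty$, the operator $-\Delta_g:W^{2,p}\cap W_0^{1,p}\to L^p$ is an isomorphism. Its inverse $G$ is symmetric with respect to $dV_g$. Local $W^{2,p}$ estimates hold in the interior and at the boundary.
\item For $f\in C(\p M)$, the function $v_f$ is continuous on $M$. It is $C^1$ up to any open part of $\p M$ on which $f$ is smooth. The strong maximum principle and Hopf's lemma hold.
\item A harmonic function on a connected open set vanishes identically if it vanishes on a nonempty open subset. By extension by zero, the same holds if its Cauchy data vanish on a nonempty open part of $\p M$.
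\end{itemize}

\subsection*{Proof of Theorem~\ref{thm:direct}}
For bounded $u$, problem \eqref{eq:main} is equivalent to
\[
u=v_f-G(qu^m).
\]
Put $C_0=\|q\|_{L^\infty}\|G\|_{L^\infty\to L^\infty}$ and choose $\epsilon_0$ with $mC_0(2\epsilon_0)^{m-1}\le1/2$. On the ball $\|u\|_{L^\infty}\le2\epsilon_0$, the map $u\mapsto G(qu^m)$ has Lipschitz constant at most $1/2$ and vanishes at $0$. Since $\|v_f\|_{L^\infty}\le\|f\|_{L^\infty}<\epsilon_0$, the right side is a contraction of this ball. Its fixed point satisfies $\|u\|_{L^\infty}\le2\|f\|_{L^\infty}$ and $\|u-v_f\|_{L^\infty}\le C_0\|u\|_{L^\infty}^m$. The regularity follows from the mapping properties of $G$. \qed

\section{Asymptotics of the Dirichlet-to-Neumann map}\label{sec:asymp}

Write $\Lambda_g=\Lambda_{g,0}$ for the linear map.

\begin{proposition}\label{prop:asymp}
For $f,f'\in C_c^\infty(\Gamma)$ we have, as $t\to0$,
\[
\langle\Lambda_{g,q}(tf),f'\rangle=t\langle\Lambda_gf,f'\rangle+t^m\int_Mq\,v_f^m\,v_{f'}\,dV_g+O(|t|^{2m-1}).
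\]
\end{proposition}

\begin{proof}
Let $u$ be the solution with boundary value $tf$. The function $u-tv_f$ vanishes on $\p M$, so Green's formula gives
\[
\int_\Gamma f'\,\p_\nu(u-tv_f)\,dS_g=\int_Mqu^mv_{f'}\,dV_g .
\]
By Theorem~\ref{thm:direct}, $u^m=t^mv_f^m+O(|t|^{2m-1})$ uniformly on $M$.
\end{proof}

\section{Proof of Theorem~\ref{thm:inverse}}\label{sec:proof}

\subsection{An integral identity}
In case (a), fix any electrode $f_0$. Let $v_f^j$ be the harmonic extension of $f$ to $M_j$. In both cases Proposition~\ref{prop:asymp} gives
\begin{equation}\label{eq:linear}
\langle\Lambda_{g_1}f,f_0\rangle=\langle\Lambda_{g_2}f,f_0\rangle,\qquad f\in C_c^\infty(\Gamma).
\end{equation}
Polarizing the term of order $m$, we see that
\[
\int_{M_j}q_j\,v^j_{f_1}\cdots v^j_{f_{m+1}}\,dV_{g_j}
\]
does not depend on $j$. All the $f_i\in C_c^\infty(\Gamma)$ are arbitrary, except that $f_{m+1}=f_0$ in case (b). In either case ten of them are free, and we set the rest equal to $f_0$. Since $v^j_{f_0}>0$ in $M_j^\circ$, we may define there
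\[
\rho_f^j=\frac{v_f^j}{v^j_{f_0}},\qquad d\sigma_j=q_j\,(v_{f_0}^j)^{m+1}\,dV_{g_j}.
\]
We obtain
\begin{equation}\label{eq:moments}
\int_{M_1^\circ}\rho^1_{f_1}\cdots\rho^1_{f_{10}}\,d\sigma_1=\int_{M_2^\circ}\rho^2_{f_1}\cdots\rho^2_{f_{10}}\,d\sigma_2 .
\end{equation}
By multilinearity and the maximum principle, this holds for all complex $f_i\in C_c(\Gamma)$. Note that $\rho^j_{f_0}=1$.

\subsection{Runge approximation}\label{sec:runge}
In this subsection and the next, $(M,g)$ is either of the two manifolds. Push $\p M$ outward by a small smooth bump supported in $\Gamma$. This produces a compact connected manifold $N\supset M$ with smooth boundary, which coincides with $M$ near $\p M\setminus\Gamma$, and for which $E=N^\circ\setminus M$ is nonempty and connected. Extend $g$ to a Lipschitz metric on $N$, and let $G_N$ be the Dirichlet inverse of $-\Delta_g$ on $N$. If $s\in C_c^\infty(E)$, then $G_Ns|_M=v_f$ for some $f\in C_c(\Gamma)$.

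\begin{lemma}\label{lem:runge}
Let $O\Subset N^\circ$ be a connected open set meeting $E$, and let $s\in L^\infty(N)$ vanish outside $O$. There are $s_k\in C_c^\infty(O\cap E)$ such that $G_Ns_k\to G_Ns$ in $L^{10}(N\setminus O)$, and in $C^1$ on compact subsets of $N\setminus\overline O$.
\end{lemma}

\begin{proof}
Suppose that $w\in L^{10/9}(N)$ vanishes on $O$ and annihilates $G_Ns'$ for all $s'\in C_c^\infty(O\cap E)$. Then $G_Nw$ is harmonic in $O$ and zero in $O\cap E$, hence zero in $O$. Thus $\int w\,G_Ns\,dV_g=\int s\,G_Nw\,dV_g=0$. The Hahn--Banach theorem gives convergence in $L^{10}$, and local elliptic estimates give convergence in $C^1$.
\end{proof}

If a connected open set $O'\subset N^\circ$ meets $E$, then every compact subset of $O'$ lies in a set $O\Subset O'$ to which the lemma applies.

\begin{lemma}\label{lem:rho}
Let $f,f'$ range over the real functions in $C_c(\Gamma)$.
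\begin{itemize}
\item[(i)] Each $\rho_f$ extends continuously to $M\setminus\Gamma$. The extension is positive if $f\ge0$ and $f\not\equiv0$.
\item[(ii)] The functions $\rho_f$ separate the points of $M\setminus\Gamma$. At each interior point the differentials $d\rho_f$ span the cotangent space, and so do the $dv_f$.
\item[(iii)] If $y\in\Gamma$ and $f(y)=0<f'(y)$, then $\rho_f/\rho_{f'}$ tends to zero at $y$.
\item[(iv)] A real function harmonic near a small closed coordinate ball $\overline B\subset M^\circ$ is a limit in $C^1(\overline B)$ of functions $v_f$.
\end{itemize}
\end{lemma}

\begin{proof}
Near a point of $\p M\setminus\Gamma$, both $v_f$ and $v_{f_0}$ are $C^1$ and vanish on $\p M$. By Hopf's lemma their quotient extends continuously, with boundary value $\p_\nu v_f/\p_\nu v_{f_0}$. Positivity follows from Hopf's lemma and the strong maximum principle. This proves (i). Part (iii) holds because $\rho_f/\rho_{f'}=v_f/v_{f'}$.

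For (ii), let $Z\subset M\setminus\Gamma$ be finite. Let $\lambda$ be a linear functional of the $1$-jets on $Z$ which annihilates every $v_f$. As $N^\circ\setminus Z$ is connected, Lemma~\ref{lem:runge} shows that $\lambda(G_Ns)=0$ for all bounded $s$ with compact support in $N^\circ\setminus Z$. Such $s$ are dense in $L^p(N)$, and $G_N:L^p(N)\to C^1(N)$ is bounded for $n<p<\infty$. Hence $\lambda(w)=0$ for every $w\in C^\infty(N)$ vanishing on $\p N$. The space of jets has finite dimension, so every such $w$ has the same $1$-jet on $Z$ as some $v_f$.

To separate $y$ from $y'$, take $w=0$ near $y'$, with $w(y)\ne0$ if $y$ is interior and $\p_\nu w(y)\ne0$ otherwise. For the differentials at $y$, take $w(y)=0$ and $dw(y)$ arbitrary.

For (iv), multiply the given function $u$ by a cutoff $\chi$ equal to one near $\overline B$. Then $\chi u=G_Ns$, where $s$ is bounded and compactly supported in the connected set $N^\circ\setminus\overline B$. Lemma~\ref{lem:runge} applies.
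\end{proof}

\subsection{Construction of complex geometrical optics solutions}
Fix a smooth chart about a point $p_0\in N^\circ$. For $p$ near $p_0$, let $\tilde z$ be affine coordinates in this chart with $\tilde z(p)=0$ and $g_{ij}(p)=\delta_{ij}$. Put $B(p,R)=\{|\tilde z|<R\}$.

\begin{proposition}\label{prop:peak}
There is $R_0>0$ with the following property. Let $p$ be sufficiently close to $p_0$, let $0<R\le R_0$, and let $x\in B(p,2R)\setminus\overline{B(p,R)}$. For large $\tau$ there are complex functions
\[
u_i=G_Ns_i,\qquad s_i\in L^\infty(N),\quad \supp s_i\subset B(p,R),\quad i=1,\dots,4,
\]
such that for every neighborhood $V$ of $x$, some $c>0$ and all large $\tau$,
\begin{equation}\label{eq:peak}
\int_V|u_1u_2u_3u_4|^2\,dV_g\ge c\,\tau^{-n/2},\qquad
\sup_{N\setminus(B(p,R)\cup V)}|u_1u_2u_3u_4|\le e^{-c\tau}.
\end{equation}
\end{proposition}

We need the following form of H\"ormander's estimate \cite[Chapter VIII]{Ho}. The proof is included because the uniformity of the constants matters. Unlabelled norms are $L^2$ norms, and $\phi''$ is the Euclidean Hessian.

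\begin{lemma}\label{lem:carleman}
Let $D\subset\R^n$ be bounded and open, and let $\phi$ be real and smooth near $\overline D$. Suppose that on $D$
\[
|\nabla\phi|\ge c_0,\qquad |\nabla\phi|+|\phi''|\le c_0^{-1},
\]
and that the trace of $\phi''$ on every two-plane containing $\nabla\phi$ is at least $c_0>0$. There are $\delta,C>0$, depending only on $n$ and $c_0$, with the following property. If $a$ is a real symmetric matrix function with $\|a-I\|_{W^{1,\infty}(D)}\le\delta$, then for all large $\tau$
\[
\tau^3\|e^{\tau\phi}v\|^2+\tau\|e^{\tau\phi}\nabla v\|^2\le C\|e^{\tau\phi}\nabla\cdot(a\nabla v)\|^2,\qquad v\in C_c^\infty(D).
\]
\end{lemma}

\begin{proof}
We may take $v$ real. Put $w=e^{\tau\phi}v$, $X=a\nabla\phi$ and $\mathcal E=\tau^3\|w\|^2+\tau\|\nabla w\|^2$. Then
\[
e^{\tau\phi}\nabla\cdot(a\nabla v)=Sw+Kw-\tau(\nabla\cdot X)w,
\]
where
\[
Sw=\nabla\cdot(a\nabla w)+\tau^2(X\cdot\nabla\phi)w,\qquad Kw=-2\tau X\cdot\nabla w .
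\]
Integration by parts differentiates $a$ only once and gives
\begin{align*}
(Sw,Kw)={}&\tau\int\big(2\phi''\nabla w\cdot\nabla w-\Delta\phi\,|\nabla w|^2\big)\\
&+\tau^3\int\big(2\phi''\nabla\phi\cdot\nabla\phi+\Delta\phi\,|\nabla\phi|^2\big)w^2+O(\delta)\mathcal E .
\end{align*}
Let $\mathbf n=\nabla\phi/|\nabla\phi|$ and $\lambda=c_0-2\phi''\mathbf n\cdot\mathbf n-\Delta\phi$. As $\tau\to\infty$,
\[
\tau(Sw,\lambda w)=\int\lambda\big(\tau^3|\nabla\phi|^2w^2-\tau|\nabla w|^2\big)+(O(\delta)+o(1))\mathcal E .
\]
The main terms in these two formulas add up to
\[
c_0\tau^3\int|\nabla\phi|^2w^2+\tau\int\mathcal Q(\nabla w),\qquad
\mathcal Q(\xi)=2\phi''\xi\cdot\xi+(2\phi''\mathbf n\cdot\mathbf n-c_0)|\xi|^2 .
\]
By hypothesis $\mathcal Q(\xi)\ge c_0|\xi|^2$ for $\xi\perp\mathbf n$. For small $\delta$ it follows that $\mathcal Q(\xi)\ge\frac{c_0}4|\xi|^2-C|X\cdot\xi|^2$ for all $\xi$. Thus, for small $\delta$ and large $\tau$,
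\[
c\,\mathcal E\le(Sw,Kw)+\tau(Sw,\lambda w)+C\tau^{-1}\|Kw\|^2\le\tfrac12\|Sw+Kw\|^2+C\tau^2\|w\|^2 .
\]
The last term and the contribution of $\tau(\nabla\cdot X)w$ are absorbed on the left.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:peak}]
Put $\kappa=1/100$. We choose small constants $\varepsilon$, $\eta$, $\delta$ in this order, depending only on $n$, and then $R_0$.

\smallskip
\emph{Step 1: inversion.} Introduce coordinates $z$ by $\tilde z=Rz/|z|^2$ on the annulus $A=\{\eta<|z|<3\}$. With $J=I-2z\otimes z/|z|^2$, the metric becomes
\[
R^2|z|^{-4}\big(I+J(g(\tilde z)-I)J\big).
\]
Since $g$ is Lipschitz, the matrix in parentheses is $I+O(R)$ in $W^{1,\infty}(A)$ for fixed $\eta$. So for small $R_0$ the annulus lies in $N^\circ$, and there the equation $\Delta_gu=0$ reads
\[
Lu:=\nabla\cdot\big(|z|^{4-2n}a\nabla u\big)=0,\qquad \|a-I\|_{W^{1,\infty}(A)}\le\delta .
\]
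We identify $x$ with its $z$ coordinate, so that $1/2<|x|<1$. Points with $|z|>1$ belong to $B(p,R)$. The hole $|z|\le\eta$ takes the place of $N\setminus B(p,R/\eta)$. We will make the solutions extremely small near this hole.

\smallskip
\emph{Step 2: weights.} For a unit vector $e$ put
\[
Q=\tfrac52\,e\otimes e-I,\qquad \phi(z)=e\cdot(z-x)+\tfrac\kappa2\,Q(z-x)\cdot(z-x).
\]
For $|z|\le3$ we have $|\phi|\le5$ and $|\nabla\phi-e|\le6\kappa$. The trace of $\phi''$ on a two-plane $\Pi$ is $\kappa(\frac52|e_\Pi|^2-2)$, where $e_\Pi$ is the projection of $e$ to $\Pi$. It is always at least $-2\kappa$. It is at least $\kappa/3$ if $\Pi$ contains a vector within distance $1/4$ of $e$.

Choose a unit vector $\omega\perp\nabla\phi(0)$. Fix a cutoff $0\le\theta\le1$, equal to one for $|z|\le1/8$ and supported in $|z|<1/4$. Define
\[
\ell(t)=\varepsilon\log t+\tfrac\varepsilon2\log(t^2+\varepsilon^2),\qquad
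\phi_\pm=\phi+\theta(z)\big(\ell(|z|)\pm\varepsilon\,\omega\cdot z\big).
\]
We have $\varepsilon\le t\ell'(t)\le2\varepsilon$. At $|z|=t$, the Hessian of $\ell(|z|)$ has trace at least
\begin{equation}\label{eq:radial}
\min\Big(\ell''+\frac{\ell'}t,\ \frac{2\ell'}t\Big)=\frac{2\varepsilon^3}{(t^2+\varepsilon^2)^2}
\end{equation}
on every two-plane. Also, $\phi_\pm-\phi=O(\varepsilon)$ in $C^2$ for $|z|\ge1/8$.

Fix $\varepsilon$ small, with $16\varepsilon<1/8$. For $16\varepsilon\le|z|\le3$ we then have $|\nabla\phi_\pm-e|\le1/4$. There the trace of $\phi_\pm''$ on planes containing $\nabla\phi_\pm$ is at least $\kappa/4$. For $0<|z|\le16\varepsilon$ the same lower bound holds on every plane, because \eqref{eq:radial} is at least $2/(257^2\varepsilon)$.

Let $\psi=\max(\phi_+,\phi_-)$. Then $\psi\le\phi$, with equality for $|z|\ge1/4$. Fix $\eta<\varepsilon$ so small that
\begin{equation}\label{eq:hole}
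\psi\le-10\qquad\text{for }0<|z|\le3\eta .
\end{equation}

The functions $\phi_\pm$ may have critical points, but they have none in
\[
D_\pm=\{z\in A:\ |z|>16\varepsilon\ \text{ or }\ \pm\omega\cdot z>-\eta^2/8\}.
\]
Indeed, if $z\in D_\pm$ and $|z|\le16\varepsilon$, then
\[
\pm\omega\cdot\nabla\phi_\pm\ge\varepsilon-\frac32\kappa|z|-\frac{2\varepsilon}{\eta^2}\cdot\frac{\eta^2}8\ge\frac\varepsilon2 .
\]
Lemma~\ref{lem:carleman} therefore applies to $\phi_\pm$ on $D_\pm$, with $c_0$ independent of $x$ and $e$.

The set $\{\phi_\pm=\psi\}$ is contained in $\{\pm\omega\cdot z\ge0\}\cup\{|z|\ge1/8\}$, so it has positive distance from $A\setminus D_\pm$. Choose cutoffs $0\le\chi_\pm\le1$ equal to one near the first set and to zero near $A\setminus D_\pm$. Apply the lemma to $\chi_\pm v$, where $v\in C_c^\infty(A)$, and add the results. Since $\phi_\pm\le\psi$, we get
\[
\tau^3\|e^{\tau\psi}v\|^2+\tau\|e^{\tau\psi}\nabla v\|^2\le C\|e^{\tau\psi}Lv\|^2+C'\big(\|e^{\tau\psi}v\|^2+\|e^{\tau\psi}\nabla v\|^2\big).
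\]
The last terms are absorbed for large $\tau$. By the Hahn--Banach theorem, for each $b\in L^2(A)$ there is a solution of $Lr=b$ in $A$ with
\begin{equation}\label{eq:solve}
\|e^{-\tau\psi}r\|\le C\tau^{-3/2}\|e^{-\tau\psi}b\|.
\end{equation}
Here $C$ depends only on $n$ and is unchanged if $\delta$ is decreased. At first the equation means that $\int r\,Lv=\int bv$ for test functions $v$. As the coefficients are Lipschitz, Friedrichs' commutator lemma and Caccioppoli's inequality give $r\in H^1_{\rm loc}(A)$, so $r$ is a weak solution in the usual sense.

\smallskip
\emph{Step 3: solutions on the annulus.} Choose a real vector $\xi$ such that $\zeta=e+i\xi$ satisfies $a(x)\zeta\cdot\zeta=0$. Let $P$ be the orthogonal projection onto $\{a(x)e,a(x)\xi\}^\perp$, and put
\[
\Theta=\tfrac54\kappa(\zeta\otimes\zeta-P),\qquad
\vartheta(z)=\zeta\cdot(z-x)+\tfrac12\Theta(z-x)\cdot(z-x).
\]
Then $\Theta a(x)\zeta=0$. Since $P=I-e\otimes e-\xi\otimes\xi+O(\delta)$, we also have $\Re\Theta=\kappa(Q-\frac14I)+O(\delta)$. For small $\delta$ and $|z-x|\le1/8$ it follows that
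\begin{gather}
\phi-\tfrac\kappa4|z-x|^2\le\Re\vartheta\le\phi-\tfrac\kappa{16}|z-x|^2,\label{eq:phase}\\
|a\nabla\vartheta\cdot\nabla\vartheta|\le C\big(\delta|z-x|+|z-x|^2\big).\notag
\end{gather}
Let $u^0=\chi_0(z-x)e^{\tau\vartheta}$, where $\chi_0$ is a fixed cutoff supported in the ball of radius $1/8$ and equal to one near $0$. On the support of $u^0$ we have $\psi=\phi$. Hence
\[
|e^{-\tau\psi}Lu^0|\le C\big(\tau^2\delta|z-x|+\tau^2|z-x|^2+\tau\big)e^{-\kappa\tau|z-x|^2/16}.
\]
By \eqref{eq:solve} there is a solution $u^\flat=u^0+r$ of $Lu^\flat=0$ in $A$ with
\begin{equation}\label{eq:remainder}
\|e^{-\tau\psi}r\|\le C(\delta+\tau^{-1/2})\tau^{-n/4}.
\end{equation}
Interior estimates on balls of radius $1/\tau$ give
\begin{equation}\label{eq:upper}
|u^\flat|+\tau^{-1}|\nabla u^\flat|\le C\tau^{n/2}e^{\tau\psi},\qquad 2\eta\le|z|\le2 .
\end{equation}

On the ball $B_\tau=\{|z-x|<\tau^{-1/2}\}$, \eqref{eq:phase} gives $|u^0|\ge\frac34e^{\tau\phi}$. We now fix $\delta$ small. By \eqref{eq:remainder} and Chebyshev's inequality, for large $\tau$,
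\begin{equation}\label{eq:lower}
|u^\flat|\ge\tfrac12e^{\tau\phi}\quad\text{on a subset of $B_\tau$ of measure at least }\tfrac78|B_\tau|.
\end{equation}

\smallskip
\emph{Step 4: solutions on $N$.} From here on constants may depend on $R$ and $N$. Let $\chi\in C_c^\infty(N^\circ)$ be supported in $2\eta\le|z|\le2$ and equal to one on $3\eta\le|z|\le3/2$. Then
\[
-\Delta_g(\chi u^\flat)=s+s',
\]
where $s$ is bounded and supported in $\{3/2\le|z|\le2\}\subset B(p,R)$, while $s'$ is supported in $\{2\eta\le|z|\le3\eta\}$. By \eqref{eq:hole} and \eqref{eq:upper}, $\|s'\|_{L^\infty}=O(e^{-9\tau})$. Thus
\[
u:=G_Ns=\chi u^\flat+O(e^{-9\tau})\qquad\text{uniformly on }N.
\]
Since $\phi\ge-5$, we have $|u|\le C\tau^{n/2}e^{\tau\phi}$ for $3\eta\le|z|\le1$. On the rest of $N\setminus B(p,R)$ we have $|u|\le Ce^{-9\tau}$. Moreover, \eqref{eq:lower} holds for $u$ with $\frac14$ in place of $\frac12$.

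\smallskip
\emph{Step 5: the tetrahedron.} Let $e_1,\dots,e_4$ be the vectors $(\pm1,\pm1,\pm1,0,\dots,0)/\sqrt3$ with an even number of minus signs. Let $\phi_i$ and $u_i$ be the weight $\phi$ and the solution $u$ for $e=e_i$. We have $\sum e_i=0$ and $0\le\sum e_i\otimes e_i\le\frac43I$, and therefore
\[
-2\kappa|z-x|^2\le\sum_{i=1}^4\phi_i(z)\le-\tfrac\kappa3|z-x|^2 .
\]
The upper bound and Step 4 give the second estimate in \eqref{eq:peak}. The four lower bounds $|u_i|\ge\frac14e^{\tau\phi_i}$ hold simultaneously on at least half of $B_\tau$. On that set $|u_1u_2u_3u_4|\ge4^{-4}e^{-2\kappa}$, which gives the first estimate.
\end{proof}

\begin{remark}
Three weights satisfying the hypotheses of Lemma~\ref{lem:carleman} would not suffice. At a maximum of their sum the three gradients would lie in one plane, and the Hessian of the sum would have positive trace on that plane. The need for four solutions is the source of our restriction on $m$.
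\end{remark}

\subsection{Proof of Theorem~\ref{thm:inverse}: identification of the manifolds}
Call an open set $O\subset M_1^\circ$ \emph{matched} if there is a $C^1$ diffeomorphism $\Phi$ from $O$ onto an open subset of $M_2^\circ$ such that
\begin{equation}\label{eq:matched}
\rho_f^2\circ\Phi=\rho_f^1\ \text{ on $O$ for all }f\in C_c(\Gamma),\qquad \Phi_*(\sigma_1|_O)=\sigma_2|_{\Phi(O)}.
\end{equation}
By Lemma~\ref{lem:rho}(ii) on $M_2$, the maps belonging to two matched sets agree on their intersection. By the same lemma on $M_1$, the combined map is injective. So every union of matched sets is matched.

\begin{proposition}\label{prop:matched}
The set $M_1^\circ$ is matched, and $\Phi(M_1^\circ)=M_2^\circ$.
\end{proposition}

\begin{proof}
Let $N\supset M_1$ and $E$ be as in Section~\ref{sec:runge}. Let $W$ be the largest connected open subset of $N^\circ$ which contains $E$ and for which $W\cap M_1^\circ$ is matched. Suppose that $W\ne N^\circ$, and take $p_0\in\p W\cap N^\circ$.

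Choose $p\in W$ close to $p_0$, and let $R$ be two thirds of the radius of the largest ball $B(p,\cdot)$ contained in $W$. Then $R\le R_0$ and
\[
\overline{B(p,R)}\subset W,\qquad B(p,2R)\not\subset W .
\]
Choose a connected open set $O_0\Subset W$ which contains $\overline{B(p,R)}$ and meets $E$. We will show that
\[
O=\big(B(p,2R)\cap M_1^\circ\big)\setminus\overline{O_0}
\]
is matched. Then $(W\cup B(p,2R))\cap M_1^\circ$ is matched, contrary to the maximality of $W$.

\smallskip
\emph{Step 1: removing the known part.} Put
\[
Y_1=M_1^\circ\setminus O_0,\qquad Y_2=M_2^\circ\setminus\Phi(O_0\cap M_1^\circ).
\]
By \eqref{eq:matched}, identity \eqref{eq:moments} remains true with $M_j^\circ$ replaced by $Y_j$. Taking five of the $f_i$ equal to $f$ and five equal to $\bar f$, we find
\[
\|\rho_f^1\|_{L^{10}(Y_1,\sigma_1)}=\|\rho_f^2\|_{L^{10}(Y_2,\sigma_2)} .
\]
Let $\mathcal X$ be the closure of the functions $\rho_f^1$ in $L^{10}(Y_1,\sigma_1)$. The map $\rho_f^1\mapsto\rho_f^2$ extends to a linear isometry $T:\mathcal X\to L^{10}(Y_2,\sigma_2)$. It commutes with conjugation and satisfies $T1=1$. By H\"older's inequality,
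\begin{equation}\label{eq:T}
\int_{Y_1}U_1\cdots U_{10}\,d\sigma_1=\int_{Y_2}TU_1\cdots TU_{10}\,d\sigma_2,\qquad U_i\in\mathcal X .
\end{equation}
Since $m\ge9$, division by $v^1_{f_0}$ is bounded from $L^{10}(Y_1,dV_{g_1})$ to $L^{10}(Y_1,\sigma_1)$. Lemma~\ref{lem:runge} therefore shows that $G_Ns/v^1_{f_0}\in\mathcal X$ for every bounded $s$ supported in $B(p,R)$.

\smallskip
\emph{Step 2: transferring a peak.} Fix $x\in O$ and take the functions $u_i$ of Proposition~\ref{prop:peak}. Set
\[
F_\tau=\prod_{i=1}^4\frac{u_i}{v^1_{f_0}},\qquad
\widetilde F_\tau=\prod_{i=1}^4T\Big(\frac{u_i}{v^1_{f_0}}\Big),\qquad
I_\tau=\int_{Y_1}|F_\tau|^2\,d\sigma_1 .
\]
By \eqref{eq:T} with two factors equal to $1$, both
\[
\mu_\tau=I_\tau^{-1}|F_\tau|^2\sigma_1|_{Y_1}\qquad\text{and}\qquad
\tilde\mu_\tau=I_\tau^{-1}|\widetilde F_\tau|^2\sigma_2|_{Y_2}
\]
are probability measures. The set $Y_1$ contains a neighborhood of $x$ and is disjoint from $B(p,R)$. Hence \eqref{eq:peak} gives $\mu_\tau\to\delta_x$ weakly as $\tau\to\infty$.

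For real $f\in C_c(\Gamma)$ put $c_f=\rho_f^1(x)$. Apply \eqref{eq:T} with the last two factors equal to $\rho_f^1-c_f$. This gives
\begin{equation}\label{eq:variance}
\int(\rho_f^2-c_f)^2\,d\tilde\mu_\tau
=\frac{\int_{Y_1}|u_1u_2u_3u_4|^2\,(v_f^1-c_fv^1_{f_0})^2\,q_1(v^1_{f_0})^{m-9}\,dV_{g_1}}
{\int_{Y_1}|u_1u_2u_3u_4|^2\,q_1(v^1_{f_0})^{m-7}\,dV_{g_1}}\longrightarrow0 .
\end{equation}
The limit follows from \eqref{eq:peak}. Indeed, the factors multiplying $|u_1u_2u_3u_4|^2$ are continuous on $M_1$. The one in the numerator vanishes at $x$, and the one in the denominator is positive there.

Let $y$ lie in the support of a weak subsequential limit of $\tilde\mu_\tau$ on the compact space $M_2$. Along that subsequence, the mass of each neighborhood of $y$ is eventually bounded below. By \eqref{eq:variance}, for any finite collection of functions $f$ there are points $y_k\in M_2^\circ$ such that $y_k\to y$ and $\rho_f^2(y_k)\to c_f$ for all of them.

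Now $c_f>0$ whenever $f\ge0$ and $f\not\equiv0$. Lemma~\ref{lem:rho}(iii), applied to two such functions, rules out $y\in\Gamma$. By Lemma~\ref{lem:rho}(i) we conclude that
\begin{equation}\label{eq:point}
y\in M_2\setminus\Gamma,\qquad \rho_f^2(y)=\rho_f^1(x)\quad\text{for all }f\in C_c(\Gamma).
\end{equation}
By Lemma~\ref{lem:rho}(ii), only one point has this property. We call it $\Phi(x)$. It follows that $\tilde\mu_\tau\to\delta_{\Phi(x)}$.

\smallskip
\emph{Step 3: regularity of $\Phi$.} Suppose that $x_k\to x$ in $O$ and $\Phi(x_k)\to y$ in $M_2$. Then $\rho_f^2(\Phi(x_k))\to\rho_f^1(x)$ for every $f$, and the argument just given shows that $y$ satisfies \eqref{eq:point}. So $\Phi$ is continuous on $O$. It is injective by Lemma~\ref{lem:rho}(ii) on $M_1$. By invariance of domain, it is a homeomorphism onto an open subset of the interior $M_2^\circ$.

Near $\Phi(x)$, suitable functions $\rho^2_{f_1},\dots,\rho^2_{f_n}$ form $C^1$ coordinates. In these coordinates $\Phi=(\rho^1_{f_1},\dots,\rho^1_{f_n})$, so $\Phi$ is $C^1$. The same argument applies to $\Phi^{-1}$. Finally $\Phi(O)\subset Y_2$, because the functions $\rho_f^1$ separate the points of $O$ from those of $O_0\cap M_1^\circ$.

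\smallskip
\emph{Step 4: the measures agree.} On $O$, the pullback of $\sigma_2$ by $\Phi$ equals $k\sigma_1$ for a continuous positive function $k$. Passing to limits in \eqref{eq:point}, we have $(TU)\circ\Phi=U$ almost everywhere on $O$ for each $U\in\mathcal X$. In particular $\widetilde F_\tau\circ\Phi=F_\tau$. For an open neighborhood $V\Subset O$ of $x$ we therefore get
\[
\tilde\mu_\tau(\Phi(V))=\int_Vk\,d\mu_\tau .
\]
As $\tau\to\infty$, the left side tends to $1$ and the right side to $k(x)$. Thus $k=1$, and $O$ is matched.

We have shown that $W=N^\circ$, so $M_1^\circ$ is matched. Exchanging the two manifolds gives a map $M_2^\circ\to M_1^\circ$ with the same properties. By Lemma~\ref{lem:rho}(ii), it is the inverse of $\Phi$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:inverse}: identification of the coefficients}
Define the positive $C^1$ function $h=(v^2_{f_0}\circ\Phi)/v^1_{f_0}$ on $M_1^\circ$. By \eqref{eq:matched},
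\begin{equation}\label{eq:h}
v_f^2\circ\Phi=h\,v_f^1,\qquad f\in C_c(\Gamma).
\end{equation}

\emph{Step 1: $\Phi$ is conformal.} Let $\hat g=\Phi^*g_2$, which is a continuous metric. In local coordinates put
\[
\gamma=\sqrt{\det g_1}\,g_1^{-1},\qquad \hat\gamma=\sqrt{\det\hat g}\,\hat g^{-1},\qquad\beta=h^2\hat\gamma .
\]
By \eqref{eq:h} and Lemma~\ref{lem:rho}(iv), every local $g_1$-harmonic function $u$ satisfies $\nabla\cdot(\hat\gamma\nabla(hu))=0$ weakly. Taking $u=1$, we see that $H=h\circ\Phi^{-1}$ is $g_2$-harmonic. For a test function $w$ we have
\[
\beta\nabla u\cdot\nabla w=\hat\gamma\nabla(hu)\cdot\nabla(hw)-\hat\gamma\nabla h\cdot\nabla(huw).
\]
Hence every local solution of $\nabla\cdot(\gamma\nabla u)=0$ also solves $\nabla\cdot(\beta\nabla u)=0$.

Fix a point $x_0$ and a symmetric matrix $B$ with $\tr(\gamma(x_0)B)=0$. Let $u_t$ solve $\nabla\cdot(\gamma(x_0+tz)\nabla u_t)=0$ in the unit ball, with boundary value $Bz\cdot z$. The energy estimate shows that $u_t\to Bz\cdot z$ in $H^1$ as $t\to0$. These functions also solve the rescaled equation with coefficient $\beta$. Passing to the limit gives $\tr(\beta(x_0)B)=0$. It follows that $\beta=c\gamma$ for a continuous positive function $c$.

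To see that $c$ is constant, use Lemma~\ref{lem:rho}(ii) to choose a local frame $X_k=\gamma\nabla v^1_{f_k}$, $1\le k\le n$. These fields lie in $W^{1,p}$ for all $p<\infty$, and both $X_k$ and $cX_k$ are divergence free. Write a coordinate field as $\p_l=\sum_kb_kX_k$ with $b_k\in W^{1,p}$. Taking the divergence gives $\sum_kX_k\cdot\nabla b_k=0$. For every test function $w$ we obtain
\[
\int c\,\p_lw=\sum_k\int c\,X_k\cdot\nabla(b_kw)=0 .
\]
Since $M_1^\circ$ is connected, $c$ is constant. As $n\ge3$, we conclude that
\begin{equation}\label{eq:conformal}
h^2\hat\gamma=c\gamma,\qquad \Phi^*g_2=(c/h^2)^{2/(n-2)}g_1 .
\end{equation}

\emph{Step 2: behavior at $\Gamma$.} Let $x_k\in M_1^\circ$ tend to $p\in\Gamma$, and suppose that $\Phi(x_k)\to y\ne p$. Choose nonzero $f,f'\ge0$ in $C_c(\Gamma)$ with $f(p)=0<f'(p)$, and with $f(y)>0$ if $y\in\Gamma$. Then $v_f^1(x_k)/v^1_{f'}(x_k)\to0$. On the other hand, $v_f^2/v^2_{f'}$ has a positive lower bound near $y$. This follows from $f(y)>0$ if $y\in\Gamma$, and from Lemma~\ref{lem:rho}(i) otherwise. This contradicts \eqref{eq:h}.

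Hence $\Phi(x)\to p$ as $x\to p$, and \eqref{eq:h} with $f'$ gives $h(x)\to1$. The same reasoning applies to $\Phi^{-1}$. So $\Phi$ extends to a homeomorphism $M_1^\circ\cup\Gamma\to M_2^\circ\cup\Gamma$ fixing $\Gamma$. The harmonic function $H$ is continuous up to $\Gamma$ with value $1$ there. By boundary regularity it is $C^1$ up to $\Gamma$.

\smallskip
\emph{Step 3: the conformal factor is one.} Choose a smooth $w$ with compact support in $M_2^\circ\cup\Gamma$ and with $w|_\Gamma=f_0$. By Step 2 and \eqref{eq:conformal}, $w\circ\Phi$ is Lipschitz on $M_1$ with boundary value $f_0$. For $f\in C_c^\infty(\Gamma)$, equations \eqref{eq:h} and \eqref{eq:conformal} give
\begin{align*}
c\,\langle\Lambda_{g_1}f,f_0\rangle
&=c\int_{M_1}\langle dv_f^1,d(w\circ\Phi)\rangle_{g_1}\,dV_{g_1}
=\int_{M_2}\langle H\,dv_f^2-v_f^2\,dH,dw\rangle_{g_2}\,dV_{g_2}\\
&=\langle\Lambda_{g_2}f,f_0\rangle-\int_\Gamma ff_0\,\p_\nu H\,dS_{g_2}.
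\end{align*}
In the last step we used that $H\nabla v_f^2-v_f^2\nabla H$ is divergence free. Together with \eqref{eq:linear}, this yields
\begin{equation}\label{eq:last}
(1-c)\langle\Lambda_{g_2}f,f_0\rangle=\int_\Gamma ff_0\,\p_\nu H\,dS_{g_2}.
\end{equation}
Take a nonzero $f\ge0$ supported in $\Gamma\setminus\supp f_0$. The right side vanishes, while $\langle\Lambda_{g_2}f,f_0\rangle<0$ by Hopf's lemma. So $c=1$. Now \eqref{eq:last} with arbitrary $f$ shows that $\p_\nu H=0$ on the open set $\{f_0>0\}$. Since $H=1$ there, unique continuation gives $H\equiv1$.

By \eqref{eq:conformal}, $\Phi^*g_2=g_1$. Also $v^2_{f_0}\circ\Phi=v^1_{f_0}$, so the equality $\Phi_*\sigma_1=\sigma_2$ gives $q_2\circ\Phi=q_1$. Finally, $\Phi$ preserves the intrinsic distances of the interiors. It therefore extends to a homeomorphism between their completions $M_1$ and $M_2$, which fixes $\Gamma$ by Step 2. This proves Theorem~\ref{thm:inverse}. \qed

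\end{document}
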